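# Intersection bundles and Deligne–Riemann–Roch without projectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eriksson and Freixas i Montplet constructed an intersection theory with values in line bundles for locally projective flat families of schemes, and later a Deligne–Riemann–Roch isomorphism for such families. We construct both for proper flat families of algebraic spaces over any base, with an explicit denominator for the determinant of cohomology. We also prove the Grothendieck–Riemann–Roch theorem of SGA 6, for perfect complexes, for all proper local complete intersection (lci) morphisms of finite-dimensional noetherian algebraic spaces.

## 1. Introduction

Algebraic spaces are quasi-compact and quasi-separated, and functors on complexes are derived. A *family of dimension $\le n$* is a proper, flat, finitely presented morphism $f\colon X\to S$ of algebraic spaces with fibres of dimension $\le n$. Let $K(X)$ be the $K$-theory space of perfect complexes and $V(X)$ its fundamental groupoid. Put $\lambda_f=\det f_*$. "Additive" means monoidal.

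### Known results

Building on [De, El, Mu, Du], the main theorem of [EF1] (Theorem 8.2 and Corollary 8.4) constructs a functorial intersection theory for **locally projective** families of schemes of pure dimension. For the Deligne pairing of line bundles on integral noetherian schemes, see also [Do].

The Deligne–Riemann–Roch isomorphism conjectured in [EF1, §9.4] is constructed and characterized in [EF2]. It is an isomorphism of $\mathbb Q$-line bundles, again for locally projective families. Rössler [Rö] obtained explicit denominators in an Adams–Riemann–Roch variant, for line bundles on certain smooth projective families.

The Riemann–Roch theorem of [SGA6] also assumes projectivity, and Exposé XIV asks for the removal of this hypothesis. Non-projective versions such as [FG] take values in Chow homology, which does not control $K_0$ or $\operatorname{Pic}$ of a singular base.

### New results

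In §2 we define a graded ring groupoid $\mathbf C^*(X)$, contravariant in $X$, with $\mathbf C^0(X)=H^0(X,\mathbb Z)$ and $\mathbf C^1(X)=\mathbf{Pic}(X)$, the groupoid of line bundles.

**Theorem A.** *For every family $X\to S$ of dimension $\le n$ there is a symmetric monoidal functor*
$$\int_{X/S}\colon \mathbf C^{n+1}(X)\to\mathbf{Pic}(S).$$
*This functor, and the following structures, commute with arbitrary base change.*

1. *Every $x\in V(X)$ has Chern classes $c_k(x)\in\mathbf C^k(X)$. Universal integral identities among Chern classes lift to natural isomorphisms. These include the Whitney formula, $c_1(x)=c_1(\det x)$, vanishing above the rank of a bundle, and the formulas for duals and tensor products. Universal diagrams of these isomorphisms commute up to sign.*
2. *Let $h\colon X'\to X$ be a family of dimension $\le n'$, and let $j\le1$. For $a\in\mathbf C^{n+1-j}(X)$ and $b\in \mathbf C^{n'+j}(X')$,*
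$$\textstyle\int_{X'/S}h^*a\cdot b\cong\int_{X/S}a\cdot h_!b.$$
*Here $h_!b$ is $\int_{X'/X}b$ if $j=1$, the fibre degree of $b$ if $j=0$, and $0$ if $j<0$.*
3. *If a regular section of a rank $r$ bundle $E$ has $S$-flat zero locus $Y$, then $\int_{X/S}c_r(E)\cdot a\cong\int_{Y/S}a|_Y$.*
4. *Let $h\colon X'\to X$ be a morphism of families of dimension $\le n$. Suppose it is an isomorphism over a quasi-compact open whose complement has fibres of dimension $<n$. Then $\int_{X'/S}h^*a\cong\int_{X/S}a$.*
5. *The isomorphisms (2)–(4) are natural and additive in $a$ and $b$, so they commute with those of (1). Those of (2) and (3) commute with one another. Those of (4) are transitive, and commute with (2) and (3) whenever the pulled-back data satisfy the hypotheses.*
6. *For the families of [EF1], $\int_{X/S}c_{k_1}(E_1)\cdots c_{k_l}(E_l)$ is functorially isomorphic to Elkik's intersection bundle.*

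No ample bundle, resolution property or equidimensionality is assumed. Theorem A attaches to every family a line distribution, in the sense of [EF1], on the Chern category $\mathfrak{CH}(X)$.

For an lci morphism $h$ with cotangent complex $\mathbb L_h$, put $\tau(x)=\operatorname{ch}(x)\operatorname{td}(\mathbb L_h^\vee)$, with homogeneous components $\tau_j(x)$.

**Theorem B.** *(1) Let $h\colon X\to Y$ be an lci morphism of virtual relative dimension $d$ between families over $S$. There is an isomorphism of $\mathbb Q$-line bundles*
$$\int_{Y/S}\operatorname{ch}(h_*x)\cdot P\;\cong\;\int_{X/S}\tau(x)\cdot h^*P .$$
*It is natural and additive in $x\in V(X)$ and $P\in\mathfrak{CH}(Y)$, and it commutes with base change. Its denominator is independent of $x$, $P$ and the base change.*

*(2) Let $f\colon X\to S$ be an lci family of pure dimension $d\ge1$ whose geometric fibres have embedding dimension $\le e$. (For smooth $f$ take $e=d$.) Put*
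$$m=d+e+2,\qquad N=\prod_{i=1}^{d+1}\bigl(2^{m+1}-2^{m+1-i}\bigr).$$
*Then $N\tau_{d+1}$ has integer coefficients, and there is an isomorphism of line bundles*
$$\lambda_f(x)^{\otimes 2N}\cong\Bigl(\int_{X/S}N\tau_{d+1}(x)\Bigr)^{\otimes2}.$$
*It is natural and additive in $x$, and compatible with base change and isomorphisms of families.*

**Theorem C.** *Let $h\colon X\to Y$ be a proper lci morphism of virtual relative dimension $d$ between noetherian algebraic spaces of finite dimension. Then*
$$\psi^2h_*x=h_*\bigl(\theta^2(\mathbb L_h)^{-1}\psi^2x\bigr)\quad\text{in }K_0(Y)[1/2],$$
*where $\theta^2$ is Bott's class. Rationally, $h_*$ maps $F_\gamma^{j+d}$ into $F_\gamma^j$, and $\operatorname{ch}(h_*x)=h_*\tau(x)$ in $\operatorname{gr}_\gamma K_0(Y)_{\mathbb Q}$.*

We do not claim that $N$ is optimal. The isomorphisms of Theorem B may depend on an auxiliary integer $m$. We do not compare our isomorphisms with those of [EF1, EF2] in the projective case. Nor do we extend the characterization in [EF2], or its compatibilities with composition and duality.

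### Methods

The projective theory cuts by ample divisors and factors morphisms through projective space. We replace the first device by a rigidity lemma (§3), which reduces the construction to bases of dimension $\le1$. We replace the second by a formula on the derived Hilbert space of two points (§5).

Integrating $K$-cohomology classes is an idea of Deligne [De]; see [AR] for curves. The filtration of §2 goes back to Brown and Gersten, and Lemma 2.1 follows Riou [Ri]. Deducing Adams–Riemann–Roch from the symmetry of $X\times X$ is due to Nori [No]; see also [Kö, Rö]. Hilbert squares are used to handle characteristic $2$ in Rost's work on the degree formula.

## 2. Filtrations and operations

### The groupoids $\mathbf C^k$

The functor $K$ is a Nisnevich sheaf. Let $F^k$ be its $k$-connective cover *as a sheaf*, with $F^k=K$ for $k\le0$. This is a multiplicative filtration, compatible with pullback, and it is also defined on derived algebraic spaces. We use three facts.

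* **(F1)** On a noetherian space of dimension $\le\delta$, the global sections of a $k$-connective Nisnevich sheaf are $(k-\delta)$-connective [CM, Theorem 3.18].
* **(F2)** On underived spaces, $F^1$ is the rank zero part of $K$, and $F^2$ is the fibre of $\det\colon F^1\to\mathbf{Pic}$.
* **(F3)** $F^k$ turns cofiltered limits with affine transition maps into colimits, because $K$ and the Nisnevich site do.

Define $\mathbf C^k(X)$ as the cokernel of $F^{k+1}(X)\to F^k(X)$ on fundamental Picard groupoids. Its objects are the points of $F^k(X)$. A morphism $a\to b$ is an isomorphism class of pairs $(z,\ a+z\cong b)$ with $z\in F^{k+1}(X)$. Thus an additive functor on $\mathbf C^k(X)$ is an additive functor on $F^k(X)$ with an additive trivialization on $F^{k+1}(X)$. As the truncated associated graded of a filtered ring, $\mathbf C^*(X)$ is a graded commutative ring groupoid.

### Supports

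Let $i\colon Z\to X$ be a closed subspace of a finite-dimensional noetherian space. Write $F^k_Z(X)$ for the sections with support in $Z$, and put
$$F^k(X|Z)=\Gamma(Z,i^{-1}F^k).$$
This space of germs is $(k-\dim Z)$-connective by (F1). A map from $F^k$ to a sheaf that is contractible outside $Z$ factors uniquely through $i_*i^{-1}F^k$. In particular, multiplication by $a\in F^r_Z(X)$ extends to a map $F^k(X|Z)\to F^{k+r}(X)$.

### Operations

Let $\mathcal B$ be a finite product of sheaves, each classifying either virtual perfect complexes of a given rank or vector bundles with a flag of given type. An *operation* is a natural map $\mathcal B\to K$ on derived algebraic spaces.

Consider the variables $\gamma^i(x-\operatorname{rk}x)$, of degree $i\geq1$. Here $x$ runs over the virtual complexes and the graded pieces of the flags, with $i\le\operatorname{rk}x$ for the latter.

**Lemma 2.1.** *There is a multiplicative filtration $\mathrm{Op}^\bullet$ of the space of operations, with a multiplicative map $\mathrm{Op}^\bullet\to\operatorname{Map}(\mathcal B,F^\bullet)$, such that:*

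* *$\pi_0\mathrm{Op}^k$ is the group of integral power series of order $\ge k$ in these variables;*
* *$\pi_1\mathrm{Op}^k=\{-1\}\cdot\pi_0\mathrm{Op}^{k-1}$, where $\{-1\}\in K_1(\mathbb Z)$.*

*Proof.* On smooth $\mathbb Z$-schemes, the slice filtration $\mathrm{Fil}^\bullet K$ is a multiplicative filtration by $\mathbb A^1$-invariant Nisnevich sheaves satisfying the projective bundle formula. Its graded pieces are $\mathbb Z(k)[2k]$, and $\mathrm{Fil}^kK(X)$ is $(k-\dim X)$-connective [BEM, Theorem 1.1].

Here $\mathbb Z(k)$ is Bloch's cycle complex [Sp, Ba], which is locally acyclic above degree $k$ [Ge, Corollary 4.4]. So $\mathrm{Fil}^kK$ is a $k$-connective sheaf, and there is a multiplicative map $\mathrm{Fil}^\bullet K\to F^\bullet$.

We have $\mathbb Z(0)=\mathbb Z$ and $\mathbb Z(1)=\mathbb G_m[-1]$. Hence $\pi_0\mathrm{Fil}^kK(\mathbb Z)=\mathbb Z$ for $k\le0$ and $\pi_1\mathrm{Fil}^kK(\mathbb Z)=\{\pm1\}$ for $k\le1$, and these groups vanish otherwise.

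Put $\mathrm{Op}^k=\operatorname{Map}_{\mathrm{Sm}_{\mathbb Z}}(\mathcal B,\mathrm{Fil}^kK)$. The sheaf $\mathcal B$ is motivically equivalent to a product of infinite Grassmannians [MV, §4]. The projective bundle formula therefore gives
$$\pi_i\mathrm{Op}^k=\prod_{\text{monomials }\mu}\pi_i\mathrm{Fil}^{k-\deg\mu}K(\mathbb Z)\cdot\mu .$$
Finally, on derived rings $\mathcal B$ is left Kan extended from smooth $\mathbb Z$-algebras [EHKSY, Appendix A]. So maps from $\mathcal B$ to a Nisnevich sheaf extend uniquely from smooth $\mathbb Z$-schemes to all derived algebraic spaces. ∎

Define $c_k(x)\in\mathbf C^k(X)$ by a fixed lift of $\gamma^k(x-\operatorname{rk}x)$ to $\mathrm{Op}^k$. By the lemma, an operation of order $\ge k$ is isomorphic in $\mathbf C^k$ to its leading term, viewed as a Chern polynomial. Universal isomorphisms are unique up to *signs*, that is, automorphisms $\{-1\}\cdot w$. This proves Theorem A(1).

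The same extension argument applies to the universal Thom class on $[\mathbb A^r/GL_r]$. So a section of a rank $r$ bundle $E$ with zero locus $Y$ gives a point $\mathrm{th}\in F^r_Y(X)$. It lifts the Koszul complex, and its image in $\mathbf C^r(X)$ is isomorphic to $c_r(E)$.

A bar, as in $\overline V$ or $\overline{\mathbf C}$, means that we identify morphisms which differ by an automorphism killed by $2$. After this identification universal isomorphisms are unique, and $\lambda_f^{\otimes2}$ is still defined. In particular, the total Chern class is a Chern functor into the strict graded ring category $\overline{\mathbf C}{}^*(X)$. The universal property in [EF1, §§5.1–5.2] then gives a functor $\mathfrak{CH}(X)\to\overline{\mathbf C}{}^*(X)$. The line distribution of §1 is obtained by composing it with $\int^{\otimes 2}$ and dividing by $2$.

## 3. A rigidity lemma

Let $S$ be a noetherian affine scheme. Let $\Phi$ be a presheaf of pointed groupoids on finite-dimensional noetherian affine $S$-schemes $T$. We point $\mathbf{Pic}$ by $\mathcal O$.

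**Lemma 3.1.** *(a) Suppose $\Phi(T)$ is connected for artinian local $T$. Then two pointed morphisms $\Phi\to\mathbf{Pic}$ admit at most one pointed isomorphism.*

*(b) Suppose $\Phi(T)$ is contractible for artinian local $T$, and connected for local $T$ of dimension $1$. Then every pointed morphism $\mu\colon\Phi\to\mathbf{Pic}$ has a unique pointed trivialization.*

*Proof.* By Krull's intersection theorem, a section of a line bundle on a noetherian scheme is determined by its pullbacks to artinian local schemes. This gives (a).

For (b), let $u\in\Phi(T_0)$ and $\mathcal L=\mu(u)$. For each artinian local $A\to T_0$, the unique isomorphism $u_A\cong0$ gives a basis $e_A$ of $\mathcal L_A$. These bases are compatible with pullback.

For noetherian $T\to T_0$, call a section of $\mathcal L_T$ *good* if it pulls back to $e_A$ for every $A\to T$. A good section is unique, is a basis, and pulls back to good sections. It therefore suffices to find one on $T_0$.

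*Step 1: $T$ is local of dimension $\le1$.* Any isomorphism $u_T\cong0$ gives a good section.

*Step 2: $T=\operatorname{Spec}R$ with $(R,\mathfrak m)$ complete local.* Put $e=\varprojlim e_{R/\mathfrak m^k}$. Say that $e$ is good at a prime $\mathfrak p$ if it induces the prescribed basis over $R_{\mathfrak p}/\mathfrak p^kR_{\mathfrak p}$ for all $k$. It is good at $\mathfrak m$.

Suppose it is good at $\mathfrak p$, and let $\mathfrak q\subset\mathfrak p$ be a prime with $\dim R_{\mathfrak p}/\mathfrak qR_{\mathfrak p}=1$. Step 1 gives a good section over $R_{\mathfrak p}/\mathfrak q^kR_{\mathfrak p}$. It agrees with $e$ modulo all powers of $\mathfrak p$, so it equals $e$. Localizing, we see that $e$ is good at $\mathfrak q$. Descending along saturated chains, $e$ is good at every prime, and hence good.

*Step 3: if good sections $e_t$ exist over all local rings of $T$, then one exists over $T$.* Extend $e_t$ to a section $e$ on a neighbourhood $U$ of $t$ all of whose associated points specialize to $t$. For $t'\in U$, both $e$ and $e_{t'}$ are good over the localizations of $\mathcal O_{T,t'}$ at its associated primes. They agree there, hence over $\mathcal O_{T,t'}$. So $e$ is good on $U$, and these sections glue by uniqueness.

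*Step 4: $T=\operatorname{Spec}R$ is local.* By induction on the dimension and Step 3, there is a good section on the punctured spectrum $U$. By Step 2 there is one over $\widehat R$. They agree on the punctured spectrum $\widehat U$ of $\widehat R$. Since $R$ and $\widehat R$ have the same local cohomology,
$$R=\widehat R\times_{\mathcal O(\widehat U)}\mathcal O(U).$$
So the two sections come from a section over $R$, which is good.

Steps 3 and 4 finish the proof. ∎

We apply the lemma to presheaves of spaces through their fundamental groupoids.

## 4. Proof of Theorem A

Our constructions involve finitely presented data and commute with base change. By (F3), noetherian approximation and étale descent, we may assume that $S$ is affine, noetherian and finite-dimensional. The same reduction applies in §7.

**The integral.** We have $\dim X_T\le n+\dim T$. By (F1), the presheaf $T\mapsto F^{n+2}(X_T)$ satisfies the hypothesis of Lemma 3.1(b). So $\lambda_f$ has a unique pointed trivialization on $F^{n+2}$, which we call *canonical*. Over an artinian base it is induced by any path to $0$ in $F^{n+2}(X)$. It is additive, by Lemma 3.1(a) applied to $F^{n+2}\times F^{n+2}$.

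The rank of $f_*a$ is zero for $a\in F^{n+1}(X)$, by (F1) on the fibres. So $\lambda_f$ is symmetric monoidal on $F^{n+1}(X)$ with values in ungraded line bundles. Together with the canonical trivialization, it defines $\int_{X/S}$.

**Proof of (3).** The fibres of $Y$ have dimension $\le n-r$. The Koszul resolution gives
$$\lambda_{X/S}(\mathrm{th}\cdot a)\cong\lambda_{Y/S}(a|_Y).$$
This comes from a homotopy between maps of sheaves into $K$-theory with supports in $Y$. It is therefore defined for germs $a$ along $Y$. On $F^{n-r+2}(X_T|Y_T)$ both sides are canonically trivialized, and the trivializations agree by Lemma 3.1(a). So the isomorphism descends to $\mathbf C^{n-r+1}(X)$.

**Proof of (2).** By (F2) and the construction of $\int_{X'/X}$, the map $h_*$ lifts to compatible maps $h_!\colon F^{n'+i}(X')\to F^i(X)$ for $i\le2$. These induce the functors $h_!$ of the statement. The projection formula gives
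$$\lambda_{X'/S}(h^*a\cdot b)\cong\lambda_{X/S}(a\cdot h_!b).$$
We must show that it matches the canonical trivializations for $a\in F^{n+2-i}(X)$ and $b\in F^{n'+i}(X')$, where $i\le2$. We may assume $S$ is artinian local. If $i\le1$, then $a\cong0$ by (F1), and the claim is clear. So let $i=2$.

We first lift $a$ to $F^n_Z(X)$ for a finite set $Z$ of closed points. Start with $Z=X$, and suppose that $z$ is a non-closed generic point of $Z$. Then $\dim\mathcal O^h_{X,z}\le n-1$. Applying (F1) to the punctured spectrum shows that $F^n_z(\operatorname{Spec}\mathcal O^h_{X,z})$ is connected. By (F3) and excision, $a$ vanishes near $z$ as a section with support in $Z$. So $Z$ can be shrunk, and noetherian induction gives the lift.

The first trivialization is now induced by a path $b\simeq0$ in the connected space $F^{n'+2}(X'|h^{-1}Z)$. The second is induced by a path $h_!b\simeq0$ in $F^2(X|Z)$.

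Represent the image of $a$ in $K$-theory with supports by a perfect complex. By Artin–Rees, this complex is $\iota_*W$, where $\iota\colon A\to X$ is an artinian closed subscheme with support $Z$ and $W\in D^b_{\rm coh}(A)$. Hence multiplication by $a$, as a map of $K$-theory sheaves, factors through restriction to $A$. Likewise multiplication by $h^*a$ factors through restriction to $X'_A$.

Both line bundles are therefore the value of
$$\det R\Gamma(A,W\otimes-)\colon K(A)\to\mathbf{Pic}(S)$$
at $y=h_{A*}(b|_{X'_A})$, and each trivialization comes from a path $y\simeq0$ in $K(A)$. The first path comes from $F^{n'+2}(X'_A)$, so it induces the canonical trivialization of $\det y$. The second does too, by the definition of $h_!$. Since $K_1(A)=\mathcal O(A)^\times$, the two paths are homotopic.

**Proof of (4).** Let $Z$ be the closed complement, and put $M=\operatorname{cone}(\mathcal O_X\to h_*\mathcal O_{X'})$. Its formation commutes with base change on $S$. Let $\mathcal M_T$ be the thick subcategory generated by the $M_T\otimes E$ with $E$ perfect on $X_T$. Its objects are bounded coherent, are supported on $Z_T$, and have perfect direct image on $T$. The presheaf
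$$U\mapsto K\bigl(\mathcal M_T\otimes_{\operatorname{Perf}(X_T)}\operatorname{Perf}(U)\bigr)$$
is a Nisnevich sheaf, because localizing invariants satisfy Nisnevich descent [CMNN, Appendix A]. It is contractible outside $Z_T$, because $R\mathcal Hom$ of bounded coherent complexes commutes with étale base change.

So $\lambda_M=\det f_*(M\otimes-)$ extends to germs along $Z_T$, naturally in $T$. Lemma 3.1 trivializes it additively on $F^{n+1}(X_T|Z_T)$. For $a\in F^{n+1}(X)$ we obtain
$$\lambda_{X'/S}(h^*a)\cong\lambda_{X/S}(a)\otimes\lambda_M(a)\cong\lambda_{X/S}(a).$$
This respects the canonical trivializations on $F^{n+2}(X)$, by Lemma 3.1(a).

**Proof of (5).** Naturality and additivity hold by construction. On objects, (2) and (3) are induced by projection formulas and Koszul augmentations, which already commute with one another for complexes.

The assertions about (4) follow from Lemma 3.1(a). For transitivity, apply it to $F^{n+1}(X_T)$. For (3), both composites are defined on $F^{n-r+1}(X_T|Y_T)$. For (2), let $g$ be the family over $X$ and fix $b$. We must compare two trivializations of $\lambda_{g^*M}(g^*a\cdot b)=\lambda_M(a\cdot g_!b)$, and both are defined for $a\in F^{n+1-j}(X_T|Z_T)$. All three spaces are connected when $T$ is artinian.

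**Proof of (6).** In [EF1, §§6.1, 7.1], intersection bundles are defined by expanding Chern classes in Segre classes. Let $E_i$ have rank $r_i$ and projective bundle $\pi_i$. By the Künneth formula, the bundle attached there to $\prod s_{k_i}(E_i)$ is
$$\lambda_f\Bigl(\prod_i\pi_{i*}(\mathcal O(1)-1)^{r_i+k_i-1}\Bigr).$$
The operation $E\mapsto\pi_*(\mathcal O(1)-1)^{r+k-1}$ has order $k$ and leading term $s_k(E)$. Now apply Lemma 2.1. ∎

## 5. The Hilbert square

In this section $h\colon X\to Y$ is a separated lci morphism of noetherian spaces, of virtual relative dimension $d\ge1$. Fibre products and zero loci are derived.

For a derived $Y$-scheme $T$, let $H_X(T)$ be the space of closed immersions $Z\to X_T$ with $Z\to T$ finite locally free of rank $2$. Write $\eta\colon H=H_X\to Y$ for the structure map. Let $q\colon B\to H$ be the universal double cover and $p\colon B\to X$ the evaluation. Put
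$$\mathcal V=q_*\mathcal O_B,\qquad L=\mathcal V/\mathcal O_H=\Lambda^2\mathcal V,\qquad\ell=q^*L.$$

Every double cover is locally pulled back from $\mathbb Z[x+y,xy]\subset\mathbb Z[x,y]$. So in all characteristics $B$ has an involution $\sigma$ and a ramification divisor $j\colon D\to B$, given by $x=y$, with $\sigma j=j$ and $\mathcal O(-D)=\ell$. Moreover, $B\times_HB$ consists of the diagonal and the graph of $\sigma$, glued along $D$. This gives natural fibre sequences
$$\ell\otimes\sigma^*W\to q^*q_*W\to W.\tag{5.1}$$

Put $\beta=(p,p\sigma)\colon B\to X\times_YX$ and $\pi=pj$. The map $\beta$ is an isomorphism away from the diagonal. Over $D$, the universal cover is the trivial square-zero extension by $\ell$. Hence $D$ is the derived projectivization $\mathbb P(\mathbb L_h)$, with $\mathcal O(1)=\ell$.

Suppose $Y=\operatorname{Spec}R$. A *chart* is an étale map $U\to X$, where $U$ is cut out in $\mathbb A=\mathbb A^r_R$ by a regular sequence $g_1,\dots,g_s$. Note that $s=r-d<r$. The space $H_{\mathbb A}$ is the usual smooth Hilbert scheme. Its double cover $B_{\mathbb A}$ is the blow-up of the ideal $I$ of the diagonal in $\mathbb A\times\mathbb A$. Therefore
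$$R\Gamma(B_{\mathbb A},\ell^k)=I^{\max(k,0)}\qquad(k>-r).\tag{5.2}$$

The space $H_U\subset H_{\mathbb A}$ is the zero locus of the $s$ sections of $\mathcal V$ defined by the $g_i$. The open set $H_U^\circ\subset H_U$ of subschemes that embed in $X$ is étale over $H_X$. These open sets, together with $X\times_YX\smallsetminus\Delta$, cover $H_X$. So $H$ is a derived algebraic space, quasi-smooth over $Y$, whose truncation is the usual Hilbert space. If $h$ is proper, then so is $\eta$, and $\eta_*$ preserves perfect complexes.

**Lemma 5.1.** *The natural maps $\mathcal O\to\beta_*\mathcal O_B$ and $\operatorname{Sym}^k\mathbb L_h\to\pi_*\ell^k$, for $k\ge0$, are equivalences.*

*Proof.* We may work in a chart. The space $U\times_YU$ is cut out by the functions $g_i(x)$ and $g_i(y)-g_i(x)$. The space $B_U\subset B_{\mathbb A}$ is cut out by the same expressions, the latter viewed as sections of $\ell$. On Koszul complexes, the first map is termwise a sum of maps $\mathcal O\to\beta_*\ell^{-b}$ with $0\le b\le s$. These are equivalences by (5.2).

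Similarly, $D\subset\mathbb P^{r-1}_U$ is cut out by $s<r$ linear forms. The direct image of its Koszul complex twisted by $\mathcal O(k)$ has terms $\Lambda^b\mathcal O^s\otimes\operatorname{Sym}^{k-b}\mathcal O^r$. This is the complex computing $\operatorname{Sym}^k\mathbb L_h$. ∎

The derived exterior square $\Lambda^2$ is defined on all quasi-coherent complexes; see [BGMN, §2]. It is $2$-excisive, commutes with pullback and filtered colimits, and has cross effect $E\otimes F$. Put
$$C_h(E)=\operatorname{fib}\bigl(\Lambda^2h_*E\to h_*\Lambda^2E\bigr).$$
Base change to $H$, followed by restriction along $B\to X\times_YH$, gives a natural map $C_h(E)\to\eta_*C_q(p^*E)$.

**Proposition 5.2.** *This map is an equivalence for every quasi-coherent complex $E$.*

*Proof.* Assume $Y=\operatorname{Spec}R$, and let $\delta_X(E)$ be the cofibre.

*Step 1: $\delta_X$ preserves colimits.* The cross effect of the source is the fibre of
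$$R\Gamma(X\times_YX,E\boxtimes F)\to R\Gamma(X,E\otimes F).$$
By the description of $B\times_HB$, the cross effect of the target is the fibre of
$$R\Gamma(B,\beta^*(E\boxtimes F))\to R\Gamma(D,\pi^*(E\otimes F)).$$
The map between them is pullback, and it is an equivalence by Lemma 5.1. So $\delta_X$ is reduced and $2$-excisive with zero cross effect, hence exact. It also preserves filtered colimits.

*Step 2: reduction to a chart and $E=\mathcal O$.* Say that a complex is *concentrated* on a subset if its derived fibres vanish at all other points. Our spaces are noetherian with bounded structure sheaf, so fibres detect equivalences. Hence the cohomology of a complex concentrated on $Z$ is unchanged by pullback along an étale map whose geometric fibres over $Z$ are single points.

Every point of $X$ has a Nisnevich neighbourhood that is a chart. So $X$ has a finite stratification such that each stratum $Z$ admits a chart $U\to X$ which is an isomorphism over $Z$. By Step 1, we may assume that $E$ is concentrated on one stratum $Z$. Then so is $\Lambda^2E$.

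The complex $C_q(p^*E)$ is concentrated on the subschemes supported in $Z$. Indeed, its fibre at a pair of distinct points $x,y$ is $E_x\otimes E_y$, and its fibre at a double point $x$ vanishes if $E_x=0$. Over this locus, both $H_U^\circ\to H_X$ and $H^\circ_U\to H_U$ have single points as fibres. Thus $\delta_X(E)=\delta_U(E|_U)$.

By Step 1 for $U$, it remains to treat a chart $X=\operatorname{Spec}A$ and $E=\mathcal O$. The map is then
$$\Lambda^2_RA\to R\Gamma(H_X,L).\tag{5.3}$$
It commutes with base change. So we may assume that the $g_i$ are generic polynomials of degree $\le\nu$, with $\nu$ as large as we wish, and that $R$ is the polynomial ring over $\mathbb Z$ on their coefficients. Then $H_X$ is a vector bundle over the Hilbert scheme of $\mathbb A^r_{\mathbb Z}$. In particular it is an ordinary smooth scheme, and the map $L\to\mathcal V$, $\bar v\mapsto v-\sigma v$, is injective.

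*Step 3: $H^i(H_X,\mathcal O)=0$ for $i>0$.* On $H_{\mathbb A}$ there are exact sequences
$$0\to L^k\to q_*\ell^k\to L^{k+1}\to0.\tag{5.4}$$
Splice them for $k\geq0$ and use (5.2). This shows that $R\Gamma(H_{\mathbb A},\mathcal O)$ is computed by
$$I^0\xrightarrow{1-\sigma}I^1\xrightarrow{1+\sigma}I^2\xrightarrow{1-\sigma}\cdots.$$
We claim that this complex is exact in positive degrees. It is defined over $\mathbb Z$, where each polynomial degree gives a bounded complex of finite free groups. So it suffices to check the claim modulo each prime.

Modulo an odd prime, a cycle $v$ is the boundary of $v/2$. Modulo $2$, put $u_i=y_i-x_i$ and filter $I^k$ by the $I^{k+l}$, $l\geq0$. The graded complexes are tails of $(\mathbb F_2[x,u],\sum u_i\,\partial/\partial x_i)$. This is a tensor product of $r$ copies of
$$\mathbb F_2[x]\xrightarrow{\partial}\mathbb F_2[x]\xrightarrow{\partial}\cdots,$$
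which is exact in positive degrees. The claim follows.

Induction with (5.2) and (5.4) now gives
$$H^i(H_{\mathbb A},L^{-b})=0\qquad(i>b,\ \ 0\le b<r).$$
The Koszul complex of $H_X\subset H_{\mathbb A}$ is built from terms $(\mathcal V^\vee)^{\otimes a}\otimes L^{-b}$ in homological degree $a+2b$, where $a+b\le s$. Such a term is filtered by line bundles $L^{-b'}$ with $0\le b'\le a+b$. So it has no cohomology above degree $a+b$, and Step 3 follows.

*Step 4: the flat locus.* By Lemma 5.1, $R\Gamma(H_X,\mathcal V)=A\otimes_RA$. This complex is connective and coconnective, hence discrete. By Step 3, $R\Gamma(H_X,L)$ is its quotient $(1-\sigma)(A\otimes_RA)$. Up to sign, (5.3) sends $a\wedge b$ to $a\otimes b-b\otimes a$. So (5.3) is an equivalence at each prime $\mathfrak p\subset R$ for which $A_{\mathfrak p}$ is $R_{\mathfrak p}$-flat.

Vanishing on a given positive-dimensional variety imposes at least $\nu+1$ linear conditions on polynomials of degree $\le\nu$. Apply this to $g_i$ and the components of $V(g_1,\dots,g_{i-1})$. It shows that the fibres over primes of height $\le\nu$ are complete intersections of codimension $s$, or empty. So $A_{\mathfrak p}$ is flat at these primes, and $\delta=\delta_X(\mathcal O)$ vanishes there.

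*Step 5: conclusion.* Koszul and Čech complexes show that $\delta$ has Tor-amplitude over $R$ in an interval whose length $w$ depends only on $r$ and $s$. Take $\nu\ge w$.

Suppose $\delta\ne0$, and let $\mathfrak p$ be minimal with $\delta_{\mathfrak p}\ne0$. The top homology $H_t(\delta_{\mathfrak p})$ is $\mathfrak p$-power torsion, so it has nonzero socle. Since $R$ is regular, this socle is $H_{t+\operatorname{ht}\mathfrak p}(\delta\otimes k(\mathfrak p))$. Hence $\operatorname{ht}\mathfrak p\le w\le\nu$, contradicting Step 4. ∎

## 6. Adams–Riemann–Roch

By [BGMN, Theorem 1.1], the $K$-theory space is functorial for polynomial functors of stable categories. So $\Lambda^2$ and $\operatorname{Sym}^k$ define operations. Write $\lambda^2$ for the first.

The Bass fundamental theorem provides a map $\{t\}\colon K(X)\to\Omega K(X\times\mathbb G_m)$ with a retraction $\partial$. Both commute with pullbacks and with direct images that preserve perfect complexes. Put
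$$\Psi=-\partial\circ\Omega\lambda^2\circ\{t\}.$$
Being a loop map, $\Psi$ is additive. For line bundles $\alpha,\alpha'$ we have $\lambda^2(\alpha'-\alpha)=\alpha^2-\alpha'\alpha$. Taking $\alpha'=\alpha$ with its automorphism $t$ gives $\Psi(\alpha)=\alpha^2$. By Lemma 2.1, $\Psi$ is the operation $\psi^2$.

Let $\rho=(\theta^2)^{-1}$. This is the multiplicative power series over $\mathbb Z[1/2]$ with $\rho(\alpha)=(1+\alpha)^{-1}$ on line bundles.

**Proposition 6.1.** *Let $h\colon X\to Y$ be a proper lci morphism of noetherian spaces, of virtual relative dimension $d$. Put $\epsilon=\max(0,1-d)$, and let $\eta\colon H\to Y$ be the Hilbert square of $X\times(\mathbb P^1)^\epsilon$. There are an additive functor $\kappa\colon\overline V(X)\to\overline V(H)$ and, for each $m\ge1$, an operation $\theta_m$ in rank $d$ and an additive natural isomorphism*
$$2^m\Psi h_*x\;\cong\;h_*\bigl(\theta_m(\mathbb L_h)\Psi x\bigr)+\eta_*\bigl((1-L)^m\kappa(x)\bigr)\tag{6.1}$$
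*in $\overline V(Y)$. They commute with base changes Tor-independent of $h$. The series $\theta_m-2^m\rho$ has order $>m-d-2\epsilon$.*

*Proof.* First let $d\ge1$. Proposition 5.2 and the additivity theorem give a homotopy of pointed maps of $K$-theory spaces
$$\lambda^2h_*-h_*\lambda^2\simeq\eta_*(\lambda^2q_*-q_*\lambda^2)p^*.$$
Apply this over $Y\times\mathbb G_m$, take loops, and compose with $\{t\}$ and $-\partial$. The result is an *additive* isomorphism
$$\Psi h_*\cong h_*\Psi+\eta_*\kappa,\qquad\kappa=(\Psi q_*-q_*\Psi)p^*.\tag{6.2}$$
By (5.1), the universal identity $\Psi(\ell w)\cong\ell^2\Psi w$, and $1-\ell\cong j_*1$, we have
$$q^*\kappa(x)\cong(\ell^2-\ell)\,\sigma^*p^*\Psi x\cong-j_*(\ell\cdot\pi^*\Psi x).$$

Define $\phi\in\mathbb Z[z]$ by $2^m=(1+z)\phi(z)+(1-z)^m$. Since $1+L\cong q_*1$, the projection formula gives
$$2^m\kappa(x)\cong q_*\bigl(\phi(\ell)\,q^*\kappa(x)\bigr)+(1-L)^m\kappa(x).$$
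Substitute this into (6.2), and use $\eta qj=h\pi$ and Lemma 5.1. We obtain (6.1) with $\theta_m=\sum b_k\operatorname{Sym}^k$, where
$$\sum b_kz^k=2^m-z\phi(z)=\frac{2^m+z(1-z)^m}{1+z}.$$

To estimate the order, evaluate on a virtual sum of line bundles $\omega=\sum\alpha_i-\sum\alpha'_l$ of rank $d$. Consider the functional
$$g\longmapsto\sum_i\operatorname*{Res}_{z=\alpha_i}\ g(z)\,z^{d-1}\frac{\prod_l(z-\alpha'_l)}{\prod_{i'}(z-\alpha_{i'})}\,dz .$$
There is no pole at $0$, because $d\ge1$. By the residue theorem, the functional sends $z^k$ to $\operatorname{Sym}^k\omega$ and $1/(1+z)$ to $\rho(\omega)$. The displayed fraction is homogeneous of degree $-d$ in $z-1$, $\alpha_i-1$ and $\alpha_l'-1$. So power series divisible by $(z-1)^m$ are sent to series of order $>m-d$, as required.

For $d\le0$, apply the case just proved to $X\times(\mathbb P^1)^\epsilon$ and the pullback of $x$. Then push the resulting operation down to $X$. This lowers orders by at most $\epsilon$, and $\chi(\mathbb P^1,\rho(\Omega^1))=1$. ∎

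Put $\Theta x=\theta_m(\mathbb L_h)\Psi x$. In terms of the Chern roots $a$ of $\mathbb L_h$, the Todd class of $\mathbb L_h^\vee$ is $\prod a/(e^a-1)$. Doubling the roots multiplies it by $2^d\operatorname{ch}\rho(\mathbb L_h)$. Hence
$$\tau_j\bigl(\rho(\mathbb L_h)\Psi x\bigr)=2^{j-d}\tau_j(x),\qquad\tau_j(\Theta x)=2^{m+j-d}\tau_j(x).\tag{6.3}$$
These are identities of universal polynomials. The first holds for all $j$, and the second for $j\le m-d-2\epsilon$.

**Proof of Theorem C.** By (F1), $(1-L)^m=0$ in $K_0(H)$ for $m>\dim H$. Likewise, operations of order $>\dim X$ vanish in $K_0(X)$. So (6.1) with $m$ large gives the first formula.

By (F1) the $\gamma$-filtrations are finite. So $\operatorname{ch}$ and $\tau$ identify rational $K_0$ with its associated graded. Suppose $\tau(x)$ is homogeneous of degree $j+d$. Then $x\in F_\gamma^{j+d}$ has leading term $\tau(x)$. By (6.3) and the first formula, $\psi^2h_*x=2^jh_*x$. So $h_*x\in F^j_\gamma$, and $\operatorname{ch}(h_*x)$ is its leading term. The remaining assertions follow by linearity. ∎

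## 7. Proof of Theorem B

Let $g\colon Y\to S$ have dimension $\le n$, so that $f=gh$ has dimension $\le n+d$. Choose $m$ so that the fibres of $H\to S$ have dimension $\le m-2$ and (6.3) holds for $j\le n+d+1$. These conditions persist under base change.

For $0\le k\le n+1$, put
$$Q_k(z)=\prod_{i=\min(0,-d)}^{k-1}(z-2^{m+i}),\qquad N_k=Q_k(2^{m+k})>0.$$
Then:

* The operation $y\mapsto Q_k(2^m\Psi)y$ has order $\ge k$ and leading term $N_k\operatorname{ch}_k(y)$.
* By (6.3), the operation $(x,\mathbb L_h)\mapsto Q_k(\Theta)x$ has order $\ge k+d$ and leading term $N_k\tau_{k+d}(x)$.

In particular, both leading terms have integer coefficients.

**Removing the remainder.** Iterating (6.1) gives an additive isomorphism
$$Q_k(2^m\Psi)h_*x\cong h_*Q_k(\Theta)x+R\bigl((1-L)^m,x\bigr).$$
Here $R(u,x)$ is a fixed integral combination of terms $\Psi^i\eta_*(u\cdot\kappa(\Theta^lx))$. It is defined for every $u\in F^m(H)$.

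Let $a\in F^{n+1-k}(Y)$. By (F1), the presheaf $T\mapsto F^m(H_T)$ satisfies the hypothesis of Lemma 3.1(b). So the pointed morphism
$$u\mapsto\lambda_g\bigl(a\cdot R(u,x)\bigr)^{\otimes2}$$
has a unique pointed trivialization. By uniqueness, it is natural and additive in $a$ and $x$. Evaluate it at $u=(1-L)^m\in F^m(H)$. Using the projection formula and Lemma 2.1, we obtain
$$\Bigl(\int_{Y/S}N_k\operatorname{ch}_k(h_*x)\cdot a\Bigr)^{\otimes2}\cong\Bigl(\int_{X/S}N_k\tau_{k+d}(x)\cdot h^*a\Bigr)^{\otimes2}.\tag{7.1}$$
This is natural and additive in $x\in V(X)$ and $a\in F^{n+1-k}(Y)$, and it commutes with base change.

**Proof of (2).** Take $Y=S$, $n=0$, $k=1$ and $a=1$. A length two subscheme of a geometric fibre is either a pair of points or a point with a tangent direction. So the fibres of $H$ have dimension at most $\max(2d,d+e-1)\le d+e$. Thus $m=d+e+2$ is admissible, and $N_1=N$. The left side of (7.1) is $\lambda_f(x)^{\otimes2N}$.

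**Proof of (1).** It remains to make (7.1) natural on the Chern category. Put
$$\widetilde{\mathbf C}^j(Y)=\operatorname{coker}\bigl(F^{\max(j,n+2)}(Y)\to F^j(Y)\bigr),$$
again modulo automorphisms killed by $2$. These groupoids form a strict graded ring category. For $j\le n+1$ there is a functor $\widetilde{\mathbf C}^j(Y)\to\overline{\mathbf C}{}^j(Y)$. By Lemma 3.1(a) applied to $F^{n+2}(Y_T)$, the isomorphism (7.1) is natural for $a\in\widetilde{\mathbf C}^{n+1-k}(Y)$.

Choose an integer $N'\geq1$ and operations $\tilde c_j$, for $1\le j\le n+1$, with $\operatorname{ch}(\tilde c_j)\equiv N'^jc_j$ modulo degree $n+2$. This is possible because $\operatorname{ch}$ preserves orders and leading terms. The $\tilde c_j$ satisfy the Whitney formula modulo order $n+2$. By Lemma 2.1, they define a Chern functor into $\widetilde{\mathbf C}^*(Y)$.

By the universal property of $\mathfrak{CH}(Y)$, for $j\le n+1$ the functor $\mathfrak{CH}^j(Y)\to\overline{\mathbf C}{}^j(Y)$, multiplied by $N'^j$, lifts to $\widetilde{\mathbf C}^j(Y)$. The lift is compatible with pullback. So (7.1) gives the required isomorphism for $P$ of degree $j\le n+1$, with bounded denominator.

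If $P$ has degree $j\ge n+2$, the left side in Theorem B(1) is trivial. The right side is also trivial when $j>n+d+1$. For the finitely many remaining $j$, clear the denominators of $\tau_{n+d+1-j}$ and apply Lemma 3.1(b) to $T\mapsto F^j(Y_T)$. This trivializes the right side. By Lemma 3.1(a), the trivialization descends to $\mathbf C^j(Y)$ and is natural and additive in both variables. ∎

## References

* [AR] E. Aldrovandi, N. Ramachandran, *Fiber integration of gerbes and Deligne line bundles*, arXiv:2101.00044.
* [Ba] T. Bachmann, *The very effective covers of KO and KGL over Dedekind schemes*, arXiv:2201.02786.
* [BEM] T. Bachmann, E. Elmanto, M. Morrow, *$\mathbb A^1$-invariant motivic cohomology of schemes*, arXiv:2508.09915.
* [BGMN] C. Barwick, S. Glasman, A. Mathew, T. Nikolaus, *K-theory and polynomial functors*, arXiv:2102.00936.
* [CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).
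* [CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent in algebraic K-theory and a conjecture of Ausoni–Rognes*, J. Eur. Math. Soc. 22 (2020).
* [De] P. Deligne, *Le déterminant de la cohomologie*, Contemp. Math. 67 (1987).
* [Do] P. Dolce, *Explicit Deligne pairing*, arXiv:1911.05367.
* [Du] F. Ducrot, *Cube structures and intersection bundles*, J. Pure Appl. Algebra 195 (2005).
* [EF1] D. Eriksson, G. Freixas i Montplet, *Deligne–Riemann–Roch and intersection bundles*, arXiv:2305.13129 (numbering of the May 2023 version).
* [EF2] D. Eriksson, G. Freixas i Montplet, *The Deligne–Riemann–Roch isomorphism*, arXiv:2509.05077.
* [EHKSY] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, *Modules over algebraic cobordism*, Forum Math. Pi 8 (2020).
* [El] R. Elkik, *Fibrés d'intersections et intégrales de classes de Chern*, Ann. Sci. ENS 22 (1989).
* [FG] W. Fulton, H. Gillet, *Riemann–Roch for general algebraic varieties*, Bull. SMF 111 (1983).
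* [Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).
* [Kö] B. Köck, *Riemann–Roch for tensor powers*, Math. Z. 233 (2000).
* [Mu] E. Muñoz García, *Fibrés d'intersection*, Compositio Math. 124 (2000).
* [MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).
* [No] M. Nori, *The Hirzebruch–Riemann–Roch theorem*, Michigan Math. J. 48 (2000).
* [Ri] J. Riou, *Algebraic K-theory, $\mathbb A^1$-homotopy and Riemann–Roch theorems*, J. Topol. 3 (2010).
* [Rö] D. Rössler, *A local refinement of the Adams–Riemann–Roch theorem in degree one*, Progr. Math. 338; see also arXiv:1904.03685.
* [SGA6] P. Berthelot, A. Grothendieck, L. Illusie, *Théorie des intersections et théorème de Riemann–Roch*, Lecture Notes in Math. 225 (1971).
* [Sp] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, Mém. SMF 157 (2018).
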